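# The Price of Privacy in Online Prediction: A Nearly Linear Bound and a Horizon-Free Bound

Claude

*Autonomous unpublished manuscript*

## Abstract

Without privacy, the number of mistakes needed to label a stream online is governed by the Littlestone dimension $d$ of the hypothesis class. Suppose that each example must remain differentially private given the predictions made for all other examples. Then the best general bound known against an adaptive adversary is quadratic in $d$, and the best bound that does not depend on the stream length $T$ is doubly exponential in $d$. We present two new predictors:

- *A nearly linear predictor*, which makes $d^{1+\gamma}\cdot\mathrm{poly}(\log(T/\delta)/\varepsilon)$ mistakes for any fixed $\gamma>0$. The optimal exponent of $d$ is therefore $1$, as it is without privacy.
- *A horizon-free predictor*, which makes $O(d^2\varepsilon^{-2}\log^5(d/(\varepsilon\delta)))$ mistakes on a stream of any length.

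Both work for every class and against adaptive adversaries. On non-realizable streams they pay only an additional constant multiple of the error of the best hypothesis. The first predictor has a parallel in robust streaming with advice: a secret can be used indefinitely if it wears out more slowly than it is replaced.

## 1 Introduction

In online prediction, an algorithm receives points $x_1,x_2,\dots$ from a domain $X$. It guesses a label $\hat y_t\in\{0,1\}$ for each point and is then told the true label $y_t$. Its performance is compared with a class $H\subseteq\{0,1\}^X$. We write $\mathrm{OPT}$ for the smallest number of errors that a hypothesis in $H$ makes on the stream, and call the stream *realizable* if $\mathrm{OPT}=0$. Littlestone [Lit88] showed that the optimal deterministic mistake bound on realizable streams is a combinatorial parameter $d$, now called the Littlestone dimension. Even a randomized algorithm must make $d/2$ mistakes in expectation when $T\ge d$.

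We study this problem when each example $(x_t,y_t)$ belongs to a different user and must be protected by differential privacy [DMNS06].

### 1.1 The Private Prediction Model

The prediction $\hat y_t$ has to depend on $x_t$, so it cannot be private with respect to user $t$. We can, however, protect user $t$ from all other users together. Kaplan, Mansour, Moran, Nissim and Stemmer [KMMNS23] formalized this by the following game, which is played with a secret bit $b$.

> For rounds $t=1,\dots,T$:
>
> 1. The Adversary may declare round $t$ to be the *challenge*. It can do so at most once.
> 2. In an ordinary round, the Adversary sends $x_t$, sees $\hat y_t$, and sends $y_t$.
> 3. In the challenge round, the Adversary submits two labeled examples. The Predictor is run on example number $b$, and its prediction is withheld from the Adversary.

**Definition 1.1 ([KMMNS23]).** A predictor is *$(\varepsilon,\delta)$-private* if for every adversary, every set $F$ of views, and both values of $b$,
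$$\Pr[\text{view}\in F\mid b]\le e^{\varepsilon}\Pr[\text{view}\in F\mid 1-b]+\delta .$$

We let the adversary choose a label after seeing the prediction, which only makes the requirement stronger. For streams fixed in advance, the definition is joint differential privacy. Privacy must hold on all streams, realizable or not.

Two general upper bounds are known for realizable streams.

**Theorem 1.2 ([KMMNS23], informal).** Every class has a private predictor that makes $d^2\varepsilon^{-2}$ mistakes against adaptive adversaries, up to factors polylogarithmic in $dT/(\varepsilon\delta)$.

**Theorem 1.3 ([San26]).** Against oblivious adversaries, every class has a jointly private predictor that makes at most $2^{2^{O(d^2)}}\varepsilon^{-2}\log^2(2/(\varepsilon\delta))$ mistakes in expectation, for every $T$.

These results leave two questions. Does privacy really square the mistake bound? Can a bound be both polynomial in $d$ and independent of $T$?

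### 1.2 Our Results

We answer the first question negatively and the second positively.

#### 1.2.1 Nearly Linear Private Prediction

**Theorem 1.4 (informal version of Theorem 3.7).** For every fixed $\gamma>0$, every class has an $(\varepsilon,\delta)$-private predictor that, with high probability against any adaptive adversary, makes at most
$$O(\mathrm{OPT})+d^{1+\gamma}\cdot\mathrm{poly}\big(\log(T/\delta)/\varepsilon\big)$$
mistakes. The degree of the polynomial depends on $\gamma$.

In particular, when $\log(T/\delta)/\varepsilon=d^{o(1)}$ and $T\ge d$, the optimal private mistake bound on realizable streams is $d^{1+o(1)}$ for every class. To our knowledge, no subquadratic bound was known for general classes in this model.

To see where $d^2$ comes from, train a non-private learner on a subsample of rate $\eta$, and predict by its expected vote plus noise. The vote is in doubt for about $d/\eta$ rounds, and in each of them one example can move it by $\eta$. Composition then requires $\eta^2\cdot d/\eta\lesssim\varepsilon^2$.

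Our approach has a parallel in the advice model of Shechner, Sadigurschi and Stemmer [SSS23]. Their streaming algorithm protects its random strings with differential privacy, following [HKMMS22], and receives a slow trickle of advice with which it builds replacements. The strings wear out more slowly than the replacements arrive, so the algorithm can keep discarding them and never runs out.

In our setting the secrets are the stored examples, and the labels play the role of advice. Every doubtful round delivers one useful new example. By Parseval's identity, the squared influences of *all* stored examples in that round add up to only $O(\eta)$. If each example is retired once its accumulated influence is too large, then examples arrive faster than they are retired.

The obstacle is that the influence of an example depends on the other examples. One user may cause a second to be retired, which may affect a third, and so on. We prevent this cascade by also retiring *sets* of examples. Retiring a set deletes its joint contribution to the vote and keeps the contributions of its proper subsets. Sets are retired at much lower thresholds than their subsets, so no user can noticeably affect the account of a set that excludes that user. The vote obtained after these deletions is a priori only a signed sum. We show that it is an expectation under a hypergraph version of Shearer's measure [She85, SS05].

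#### 1.2.2 Horizon-Free Private Prediction

**Theorem 1.5 (informal version of Theorem 4.1).** Every class has an $(\varepsilon,\delta)$-private predictor that does not know $T$ and, against any adaptive adversary, always makes at most
$$O\big(\mathrm{OPT}+d^2\varepsilon^{-2}\log^5(d/(\varepsilon\delta))\big)$$
mistakes.

Compared with Theorem 1.3, the dependence on $d$ drops from doubly exponential to nearly quadratic, at the price of a higher power of the logarithm. The construction is a gradual form of sketch switching [BJWY22, SSS23]. As the stream moves away from being realizable, the predictor fades from one ensemble into a less sensitive one, and the total leakage forms a convergent series.

**Remark 1.6.** Our bounds are information-theoretic, and the predictors are not computationally efficient. We do not determine the optimal dependence on $\varepsilon$, or whether $d^{\gamma}$ can be replaced by a polylogarithmic factor. We also do not know whether one predictor can be both nearly linear and horizon-free.

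### 1.3 Additional Related Works

In private online *learning*, the algorithm publishes a whole hypothesis in every round. Golowich and Livni [GL21] and Lyu [Lyu25] gave upper bounds for this harder task. Cohen et al. [CLNSS24] showed that its mistake bound must grow with $T$, and gave a horizon-free predictor for point functions. Moran and Yan [MY26] obtained a nearly linear dependence on $d$ for private PAC learning. Private prediction from a fixed training sample was studied in [DF18, BTT18, Yan26], mostly through subsample-and-aggregate [NRS07]. Naor et al. [NNSY23] renew the training sample using i.i.d. queries.

Charging privacy loss to individual records and dropping the exhausted ones is due to [KMS21, FZ21]. There, the charge to a record is determined by that record and the public transcript, so no cascade can arise. Blanc [Bla23] bounds the average leakage of queries on subsamples in the context of adaptive data analysis. Our hierarchy of thresholds resembles the derivative conditions of Kim and Vu [KV00].

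## 2 Preliminaries

Throughout, $\varepsilon\in(0,1]$, $\delta\in(0,1/2]$, $T\ge2$, and $H$ has Littlestone dimension $1\le d<\infty$. We set $\beta=\delta/5$. For a finite multiset $S$ of examples, $\mathrm{opt}(S)$ is the least number of errors on $S$ of a hypothesis in $H$. We write $S+v$ for $S$ with $v$ added.

We use one standard fact about the dimension [Lit88]. For every nonempty $G\subseteq H$ and every $x$, at least one of the two classes $G_{x,y}=\{h\in G:h(x)=y\}$ has smaller dimension than $G$. The empty class has dimension $-1$.

### 2.1 A Lipschitz Potential

We need a non-private learner whose progress cannot be undone by removing a few examples. The following lemma is a variant of known results on mistake bounds with label errors [AL99, FHMM23].

**Lemma 2.1.** There are a function $W$ on finite multisets of examples and a rule $\mathrm{Pred}(S,x)\in\{0,1\}$ such that:

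- (a) $W(\emptyset)\le5d$ and $W(S)\ge-5\,\mathrm{opt}(S)$.
- (b) $0\le W(S)-W(S+(x,y))\le5$.
- (c) If $\mathrm{Pred}(S,x)\ne y$, then $W(S+(x,y))\le W(S)-1$.

*Proof.* We first give a deterministic learner that makes at most $5(d+\mathrm{OPT})$ mistakes. It keeps a weighted collection of subclasses, initially $H$ with weight $1$. Each subclass $G$ votes for a label $y$ that maximizes the dimension of $G_{x,y}$, and the learner follows the weighted majority. After a mistake on $(x,y)$, every subclass $G$ that voted wrongly is replaced by $G$ and $G_{x,y}$, each with a quarter of its weight.

Each mistake multiplies the total weight by at most $3/4$. Fix a best hypothesis $h$. At every split, follow $G_{x,y}$ if $h(x)=y$, and follow $G$ otherwise. This lineage always contains $h$, so it splits at most $d+\mathrm{OPT}$ times. Hence the number $m$ of mistakes satisfies $(3/4)^m\ge4^{-(d+\mathrm{OPT})}$, which gives $m\le5(d+\mathrm{OPT})$.

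Now consider finite binary trees in which each internal node carries a point and has two outgoing edges, labeled $0$ and $1$. A root-to-leaf path $\pi$ is a sequence of examples. Define
$$W(S)=\sup_{\text{trees}}\ \min_{\pi}\ \big(|\pi|-5\,\mathrm{opt}(S+\pi)\big).$$
Walking down a tree and always contradicting the learner above shows that $W(\emptyset)\le5d$. The one-node tree gives the rest of (a). Item (b) holds because one more example raises $\mathrm{opt}$ by $0$ or $1$.

Thus $W$ is finite and integer-valued, and the supremum is attained. Joining two optimal trees under a root labeled $x$ shows that $W(S)\ge1+\min_yW(S+(x,y))$. Item (c) follows by letting $\mathrm{Pred}(S,x)$ be a label $y$ that maximizes $W(S+(x,y))$. ∎

### 2.2 Preliminaries from Differential Privacy

#### 2.2.1 Composition with Adaptive Parameters

The next lemma is a form of the privacy filter of [FZ21].

**Lemma 2.2.** Let $P^0,P^1$ be two laws of a finite sequence $Y_1,Y_2,\dots$. Suppose that for each $i$ there is a number $v_i\ge0$, determined by $Y_{<i}$, for which one of the following holds:

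- the two conditional laws of $Y_i$ are Gaussians of a common variance $\sigma^2$ whose means are $v_i\sigma$ apart;
- the two conditional laws of $Y_i$ have likelihood ratio in $[e^{-v_i},e^{v_i}]$.

If always $\sum_iv_i^2\le r^2:=\varepsilon^2/(8\ln(1/\beta))$, then $P^b(F)\le e^\varepsilon P^{1-b}(F)+\beta$ for every $b$ and $F$.

*Proof.* Let $L_i$ be the log-likelihood ratio of step $i$. Under $P^b$ and given the past, $L_i-\mathbb EL_i$ is subgaussian with variance proxy $v_i^2$. In the second case this is Hoeffding's lemma. Since $\mathbb Ee^{-L_i}=1$, it follows that $\mathbb EL_i\le v_i^2/2$. The Chernoff bound for martingales now shows that $\sum_iL_i\le r^2/2+\varepsilon/2\le\varepsilon$, except with probability $e^{-\varepsilon^2/(8r^2)}=\beta$. ∎

#### 2.2.2 Noisy Counters

We use the binary tree counter of [DNPR10, CSS11]. Let $\ell=\lfloor\log_2T\rfloor+1$. A counter receives at most $T$ real inputs. Whenever a dyadic block of inputs is completed, it stores the sum of the block plus fresh $N(0,\sigma^2)$ noise. After each input it *reports* the running total, computed from at most $\ell$ noisy block sums.

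The blocks have $\ell$ possible lengths, and blocks of equal length are disjoint. So if two input sequences are at $\ell_1$ distance $\Delta$, their vectors of block sums are at squared Euclidean distance at most $\ell\Delta^2$.

## 3 Nearly Linear Private Prediction

### 3.1 Subsampling with Retired Sets

Let $V$ be a finite set and let $\mathcal R$ be a family of nonempty subsets of $V$, called *retired*. Let $\mathcal K$ be the family of subsets of $V$ that contain no retired set. We say that $\mathcal R$ is *$D$-sparse* if every element shares a retired set with at most $D$ other elements. We assume $D\ge1$.

For $\varphi:2^V\to\mathbb R$, let $\hat\varphi(C)=\sum_{B\subseteq C}(-1)^{|C\setminus B|}\varphi(B)$, so that $\varphi(S)=\sum_{C\subseteq S}\hat\varphi(C)$. Under independent subsampling at rate $u$, the mean of $\varphi$ is $\sum_Cu^{|C|}\hat\varphi(C)$. The next lemma shows that we still have a mean after deleting the terms with $C\notin\mathcal K$. Its proof adapts the usual induction for the local lemma (see [SS05], and [GMPST24] for hypergraphs).

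**Lemma 3.1 (Positivity).** Let $\mathcal R$ be $D$-sparse, let $0\le u\le1/(4D)$, let $A\in\mathcal K$, and let $U\subseteq V\setminus A$. There is a random set $S\subseteq U$ such that $\Pr[C\subseteq S]=u^{|C|}\mathbf 1[A\cup C\in\mathcal K]$ for all $C\subseteq U$. Consequently, for every $\varphi$,
$$\mathbb E\,\varphi(S)=\sum_{C\subseteq U,\ A\cup C\in\mathcal K}u^{|C|}\hat\varphi(C).$$

*Proof.* For disjoint $B,Y\subseteq V$, put $Z(B,Y)=\sum_{C\subseteq Y,\ B\cup C\in\mathcal K}(-u)^{|C|}$. We show by induction on $|Y|$, for all $B$ at once, that $Z(B,Y)\ge0$ and that
$$(1-2u)\,Z(B,Y-v)\le Z(B,Y)\le Z(B,Y-v)\qquad\text{for } v\in Y.$$
The base case is $Z(B,\emptyset)=\mathbf 1[B\in\mathcal K]$. For the step we use the identity
$$Z(B,Y)=Z(B,Y-v)-u\,Z(B+v,Y-v),$$
which gives the upper bound at once.

For the lower bound, obtain $Y'$ from $Y-v$ by removing the at most $D$ elements that share a retired set with $v$. No retired set containing $v$ meets $Y'$. Hence $Z(B+v,Y')$ equals $Z(B,Y')$ if $B+v\in\mathcal K$, and equals $0$ otherwise. By induction,
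$$Z(B+v,Y-v)\le Z(B+v,Y')\le Z(B,Y')\le(1-2u)^{-D}Z(B,Y-v)\le2Z(B,Y-v).$$
This gives the lower bound, and with it nonnegativity.

Now give each $S\subseteq U$ the mass $u^{|S|}Z(A\cup S,U\setminus S)\ge0$. By inclusion–exclusion, the supersets of $C$ have total mass $u^{|C|}\mathbf 1[A\cup C\in\mathcal K]$. Taking $C=\emptyset$ shows that the masses sum to $1$. ∎

**Lemma 3.2 (Total influence).** Let $\mathcal R$ be $D$-sparse, let $\lambda>0$, and let $\eta=1/(4D(1+\lambda))$. For $f:2^V\to\{0,1\}$, define
$$g(B)=\sum_{C\in\mathcal K,\ C\supseteq B}\eta^{|C|}\hat f(C),\qquad p=g(\emptyset).$$
Then $p\in[0,1]$ and $\sum_{B\ne\emptyset}\lambda^{|B|}g(B)^2\le p(1-p)$.

*Proof.* Let $U$ contain each element of $V$ independently with probability $1/(1+\lambda)$. By Lemma 3.1,
$$F:=\sum_{C\in\mathcal K,\ C\subseteq U}(4D)^{-|C|}\hat f(C)\in[0,1].$$
The variables $\xi_v=(1+\lambda)\mathbf 1[v\in U]-1$ are independent, with mean $0$ and variance $\lambda$. Moreover,
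$$F=\sum_{C\in\mathcal K}\eta^{|C|}\hat f(C)\prod_{v\in C}(1+\xi_v)=\sum_Bg(B)\prod_{v\in B}\xi_v .$$
So $F$ has mean $p$ and variance $\sum_{B\ne\emptyset}\lambda^{|B|}g(B)^2$. A variable in $[0,1]$ with mean $p$ has variance at most $p(1-p)$. ∎

**Lemma 3.3 (Cost of a retirement).** Let $\mathcal R$ be $D$-sparse and let $\eta\le1/(4D)$. Suppose that $|\varphi(S+v)-\varphi(S)|\le5$ for all $S,v$. Then retiring one more set changes $\sum_{C\in\mathcal K}\eta^{|C|}\hat\varphi(C)$ by at most $5\eta$.

*Proof.* Let $A$ be the new set. If $A\notin\mathcal K$, nothing changes. Otherwise, for $S\subseteq V\setminus A$ let $\psi(S)=\sum_{B\subseteq A}(-1)^{|A\setminus B|}\varphi(S\cup B)$. Then $|\psi|\le5\cdot2^{|A|-1}$ and $\hat\psi(C)=\hat\varphi(A\cup C)$. By Lemma 3.1 with $U=V\setminus A$, the deleted terms sum to $\eta^{|A|}\,\mathbb E\psi(S)$. This is at most $5\eta(2\eta)^{|A|-1}\le5\eta$ in absolute value. ∎

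### 3.2 A Generic Construction

Fix an integer $J\ge1$, the size of the largest sets that we retire. We divide the stream into *segments* and identify each example with its round number. Within a segment, $V$ is the set of stored examples. The quantity $o_t$ is the value of $\mathrm{opt}$ on the examples of the segment up to round $t$, and is $0$ before the segment's first round.

---

**Algorithm RetireSets**

**Constants.**
$$M=2(T+1)^{J+2},\qquad \sigma^{-2}=32\ell^2\ln(2M/\beta),\qquad \theta=\frac{\varepsilon^2\sigma^2}{2^{J+10}\,\ell\ln(1/\beta)},$$
$$\theta_i=\theta^{2^{i-1}},\quad w=\frac1{\theta_J},\quad D=4Jw,\quad \lambda=2560\,w^5d^{1/J},\quad \eta=\frac1{4D(1+\lambda)},\quad Q=\frac d\eta .$$

**To start a segment,** set $V=\mathcal R=\emptyset$, discard all counters, and open a new *restart counter*.

**In round $t$:**

1. Receive $x_t$. For $S\subseteq V$ let $f_t(S)=\mathrm{Pred}(S,x_t)$. Compute
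$$g_t(B)=\sum_{C\in\mathcal K,\ C\supseteq B}\eta^{|C|}\hat f_t(C),\qquad p_t=g_t(\emptyset),\qquad a_t(A)=\sum_{B\supseteq A}w^{|B|}g_t(B)^2\quad(A\ne\emptyset).$$
2. Draw the noisy vote $p_t+N(0,\sigma^2)$. Predict $1$ if it is at least $1/2$, and $0$ otherwise.
3. Receive $y_t$ and add $t$ to $V$.
4. For each $A\subseteq V-t$ with $1\le|A|\le J$, feed $a_t(A)/\theta_{|A|}$ to the counter of $A$. If the counter reports at least $1/2$, add $A$ to $\mathcal R$.
5. Open a counter for each $A\subseteq V$ with $t\in A$ and $|A|\le J$.
6. Feed $(o_t-o_{t-1})/Q$ to the restart counter. If it reports at least $1/2$, start a new segment.

---

All of these sums are well defined even if $\mathcal R$ is not sparse. Note that $g_t(B)=0$ unless $B\in\mathcal K$. In particular, $a_t(A)=0$ until all elements of $A$ have been stored, and again after $A$ has been retired.

Write $e_t=|p_t-y_t|$. Below, sums over rounds $\tau\le t$ range over the current segment. The *exposure* of a nonempty set $A$ is
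$$E_t(A)=\sum_{\tau\le t}a_\tau(A).$$

The algorithm draws at most $M$ Gaussians. Call an execution *good* if all of its noise terms have absolute value at most $1/(4\ell)$. By the choice of $\sigma$, an execution is good with probability at least $1-\beta$, whatever the adversary does. In a good execution, every noisy vote and every report is accurate to within $1/4$.

**Lemma 3.4 (Retirement is slower than arrival).** In a good execution, the following hold after Step 4 of every round $t$.

1. $\sum_{A\ne\emptyset}a_t(A)\le e_t/(40w^2)$, and $e_t\le1$.
2. $o_t\le Q$ and $\sum_{\tau\le t}e_\tau\le10(Q+o_t)$.
3. $E_t(A)\le\theta_{|A|}$ whenever $1\le|A|\le J+1$.
4. $\sum_{A\ni s}E_t(A)\le2^J\theta$ for every $s\in V$.
5. $\mathcal R$ is $D$-sparse.

*Proof.* We use induction on the rounds of a segment. Thus $\mathcal R$ is $D$-sparse at the start of round $t$, and was $D$-sparse at all earlier times. We use twice the observation that a set $A$ retired in some round $\tau$ has
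$$E_\tau(A)\ge\theta_{|A|}/4\ge1/(4w).\tag{1}$$

*Item 1.* By Lemma 3.2, $p_t\in[0,1]$ and $\sum_{B\ne\emptyset}\lambda^{|B|}g_t(B)^2\le e_t$. Therefore
$$\sum_{A\ne\emptyset}a_t(A)\le\sum_{B\ne\emptyset}(2w)^{|B|}g_t(B)^2\le\frac{2w}\lambda\,e_t\le\frac{e_t}{40w^2}.$$

*Item 2.* The segment did not end in an earlier round, so $o_t\le3Q/4+1\le Q$. Consider the potential
$$\Phi=\sum_{C\in\mathcal K}\eta^{|C|}\,\widehat W(C),$$
which is at most $5d$ at the start of the segment.

Let $S$ be the random set of Lemma 3.1 at the start of round $\tau$, with $A=\emptyset$, $U=V$ and $u=\eta$. Then $\Pr[f_\tau(S)\ne y_\tau]=e_\tau$. Step 3 of that round changes $\Phi$ by
$$\sum_{C\in\mathcal K}\eta^{|C|+1}\,\widehat W(C+\tau)=\eta\,\mathbb E\big[W(S+\tau)-W(S)\big]\le-\eta e_\tau,$$
where $\mathcal K$ is the family before the step and the inequality uses Lemma 2.1(b,c).

Each retirement raises $\Phi$ by at most $5\eta$, by Lemma 3.3. By (1) and Item 1, the number of sets retired before round $t$ is at most
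$$4w\sum_{A\neq\emptyset}E_{t-1}(A)\le\frac1{10}\sum_{\tau<t}e_\tau .$$

Finally, after Step 3 of round $t$, the potential is the mean of $W$ on a random set that contains each example with probability at most $\eta$. Lemma 2.1(a) gives $\Phi\ge-5\eta o_t$. Altogether,
$$-5\eta o_t\le5d-\eta\sum_{\tau\le t}e_\tau+\frac\eta2\sum_{\tau\le t}e_\tau,$$
which is the claim.

*Item 3.* Let $G(B)=\sum_{\tau\le t}g_\tau(B)^2$. By Item 2, $\sum_{\tau\le t}e_\tau\le20Q\le640Jdw\lambda$. Lemma 3.2 and the choice of $\lambda$ then give
$$\sum_{|B|>J}(2w)^{|B|}G(B)\le\Big(\frac{2w}\lambda\Big)^{J+1}640Jdw\lambda=\frac{1280J\,2^Jw^{J+2}}{2560^Jw^{5J}}\le w^{-2}=\theta_{J+1}.\tag{2}$$
This proves the claim for $|A|=J+1$.

Let $|A|\le J$. If $A$ was retired before round $t$, its exposure does not change. Otherwise $E_{t-1}(A)\le\frac34\theta_{|A|}$, and Item 1 gives $a_t(A)\le\frac1{4w}\le\frac14\theta_{|A|}$.

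*Item 4.* We have $\sum_{A\ni s}E_t(A)=\sum_{B\ni s}2^{|B|-1}w^{|B|}G(B)$. The terms with $|B|\le J$ sum to at most $2^{J-1}E_t(\{s\})\le2^{J-1}\theta$. The remaining terms sum to at most $\theta$, by (2).

*Item 5.* Since $2^J\theta\le1$, Item 4 and (1) show that each element lies in at most $4w$ retired sets. Each of these sets has at most $J$ elements. ∎

**Lemma 3.5.** In a good execution, RetireSets makes at most $200\,\mathrm{OPT}+40Q$ mistakes.

*Proof.* A mistake in round $t$ implies $e_t\ge1/4$. By Item 2 of Lemma 3.4, a segment whose final value of $o_t$ is $o$ contains at most $40(Q+o)$ mistakes. These final values sum to at most $\mathrm{OPT}$. A segment that ends with a restart has $o\ge Q/4$, so there are at most $1+4\,\mathrm{OPT}/Q$ segments. Summing over the segments proves the bound. ∎

**Lemma 3.6.** RetireSets is $(\varepsilon,\delta)$-private.

*Proof.* We may assume that the adversary is deterministic. Let $s$ be the challenge round.

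*The record.* Call a Gaussian draw *hidden* if it belongs to the vote of round $s$, or to the counter of a set that contains $s$. All such draws occur after the challenge is declared. The *record* of an execution has one entry for each draw. For a hidden draw, the entry is the noise itself. For any other draw, it is the noisy vote or the noisy block sum. We pad the record to length $M$ with independent $N(0,\sigma^2)$ entries.

Without reference to $b$, the record determines the adversary's view, the segment boundaries, the order of the draws, and the retirement times of all sets that do not contain $s$. Together with $b$, it determines the whole execution. So given the earlier entries, entry $i$ has law $N(\mu_i^b,\sigma^2)$, where $\mu_i^b$ is a function of those entries. It suffices to compare the two laws $P^0,P^1$ of the record.

*Reference means.* We define a third sequence of means $\mu_i^\perp$ that does not depend on $b$. Within the segment of $s$, compute the votes and counter inputs as if round $s$ had been skipped. That is, feed $0$ to all counters in round $s$, and afterwards use $\mathcal K^\perp=\{C\in\mathcal K:s\notin C\}$ and the values $o_t^\perp$ of $\mathrm{opt}$ without example $s$. Retirements and restarts are still read off the record. Both $\mathcal K^\perp$ and the coefficients $\hat f_t(C)$ for $t>s$ and $s\notin C$ are independent of $b$.

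For hidden entries, padding entries, and entries in other segments, we have $\mu_i^0=\mu_i^1$, and we let $\mu_i^\perp$ be this common value.

We claim that in every good execution with bit $b$,
$$\sum_i(\mu_i^b-\mu_i^\perp)^2\le2^{J+5}\ell\theta=\frac{\varepsilon^2\sigma^2}{32\ln(1/\beta)}.\tag{3}$$
Let $E(\cdot)$ denote exposure in this execution at the end of the segment of $s$. For a round $t>s$ of that segment and a set $B\not\ni s$, the definition of $g_t$ gives
$$g_t^\perp(B)=g_t(B)-g_t(B+s).\tag{4}$$
We bound three kinds of entries.

*Votes.* By (4), their contribution to (3) is $\sum_tg_t(\{s\})^2\le E(\{s\})\le\theta$.

*The restart counter.* We always have $o_t-o_t^\perp\in\{0,1\}$, so corresponding block sums differ by at most $1/Q$. They can differ only if $o$ or $o^\perp$ increases inside the block. Both sequences are nondecreasing, integer-valued and at most $Q$, so this happens for at most $2Q$ blocks of each length. The contribution is at most $2\ell/Q\le\ell\theta$.

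*Set counters.* Fix $A\not\ni s$ with $|A|=j$, where $1\le j\le J$. For $t>s$, expanding the square in (4) gives
$$a_t(A)-a_t^\perp(A)=\Big(1-\frac1w\Big)a_t(A+s)+2\sum_{B\supseteq A,\ s\notin B}w^{|B|}g_t(B)\,g_t(B+s).$$
Here we used $\sum_{B\supseteq A,\,s\notin B}w^{|B|}g_t(B+s)^2=a_t(A+s)/w$. Apply Cauchy–Schwarz over $B$ and $t$, and add the contribution of round $s$. This yields
$$\Delta(A):=\sum_t|a_t(A)-a_t^\perp(A)|\le E(A+s)+2\sqrt{E(A)E(A+s)/w}+a_s(A).$$
By Item 3 of Lemma 3.4, $E(A+s)\le\theta_{j+1}=\theta_j^2$ and $a_s(A)\le E(A)\le\theta_j$. Also $w\theta_j\ge1$. Therefore
$$\frac{\Delta(A)^2}{\theta_j^2}\le3\Big(\frac{E(A+s)^2}{\theta_j^2}+\frac{4E(A)E(A+s)}{w\theta_j^2}+\frac{a_s(A)^2}{\theta_j^2}\Big)\le15\,E(A+s)+3w\,a_s(A).$$
By Items 1 and 4, the right-hand side sums over $A$ to at most $15\cdot2^J\theta+\theta$. By Section 2.2.2, the set counters thus contribute at most $(15\cdot2^J+1)\ell\theta$.

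Adding the three contributions proves (3).

*Conclusion.* Define a law $\bar P^b$ that uses the mean $\mu_i^b$ as long as the running sum in (3), including term $i$, respects the bound, and uses $\mu_i^\perp$ from then on. By (3), $\bar P^b$ is within total variation distance $\beta$ of $P^b$. Along every record, the means of $\bar P^0$ and $\bar P^1$ are at squared distance at most four times the bound in (3). So Lemma 2.2 applies to them, and for every $F$,
$$P^b(F)\le e^\varepsilon P^{1-b}(F)+(2+e^\varepsilon)\beta\le e^\varepsilon P^{1-b}(F)+\delta.\qquad∎$$

Our constants satisfy $1/\theta=O(J2^J\varepsilon^{-2}\log^5(T/\delta))$ and $Q=O(J\,\theta^{-3\cdot2^J}d^{1+1/J})$. Lemmas 3.5 and 3.6 therefore give our main theorem.

**Theorem 3.7.** Let $H$ be any class of Littlestone dimension $d\ge1$, and let $J\ge1$ be an integer. Algorithm RetireSets is $(\varepsilon,\delta)$-private. Against every adaptive adversary, with probability at least $1-\delta$, it makes at most
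$$200\,\mathrm{OPT}+d^{\,1+1/J}\Big(\frac{2^J\log(T/\delta)}{\varepsilon}\Big)^{O(2^J)}$$
mistakes in $T$ rounds, where the implied constant is absolute.

Theorem 1.4 follows by taking $J=\lceil1/\gamma\rceil$. If $\log(T/\delta)/\varepsilon=d^{o(1)}$, then letting $J$ grow slowly enough makes the second term $d^{1+o(1)}$.

## 4 Horizon-Free Private Prediction

This section proves the following theorem about the algorithm FadeEnsembles, which is specified below.

**Theorem 4.1.** Let $H$ be any class of Littlestone dimension $d\ge1$. Algorithm FadeEnsembles does not depend on $T$ and is $(\varepsilon,\delta)$-private for every $T$. On every stream, with probability $1$, it makes at most
$$560\,\mathrm{OPT}+O\big(d^2\varepsilon^{-2}\log^5(d/(\varepsilon\delta))\big)$$
mistakes.

Let $\mathrm{OPT}_t$ be the value of $\mathrm{opt}$ on the first $t$ examples. Define $\phi:[0,1]\to[0,1]$ to be $0$ on $[0,\frac14]$ and $1$ on $[\frac34,1]$, and in between by
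$$\ln\frac{\phi(p)}{1-\phi(p)}=\frac1{3/4-p}-\frac1{p-1/4}.$$
Its rapidly vanishing tails play the same role as those of the bounded noise in [DK22].

---

**Algorithm FadeEnsembles**

**Constants.** For $j\ge1$ let
$$n_j=280\,d\,2^j,\qquad L_j=12+3\ln(n_j2^j/\beta),\qquad \nu_j=8L_j^2\,2^{-j}.$$
Let $j_0\ge1$ be the least integer with $\sum_{j\ge j_0}n_j\nu_j^2\le\varepsilon^2/(8\ln(1/\beta))$.

**In round $t$:**

1. Receive $x_t$. Let $q_{t,j}=\Pr[\mathrm{Pred}(S,x_t)=1]$, where $S$ contains each earlier example independently with probability $2^{-j}$.
2. Let $k_t=2^{j_0}+\mathrm{OPT}_{t-1}/d$. Write $\log_2k_t=j+\alpha$ with $j$ an integer and $0\le\alpha<1$. We say that round $t$ is in *phase* $j$.
3. Let $p_t=(1-\alpha)q_{t,j}+\alpha q_{t,j+1}$, and predict $1$ with probability $\phi(p_t)$.
4. Receive $y_t$ and store the example.

---

Since $L_j=O(j+\log(d/\delta))$, the series defining $j_0$ is $O(dL_{j_0}^42^{-j_0})$. Hence
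$$2^{j_0}=O\big(d\,\varepsilon^{-2}\log^5(d/(\varepsilon\delta))\big).$$
For $j\ge j_0$ we also have $\nu_j\le1$, and so $2^{2-j}\le1/L_j\le1/12$.

**Lemma 4.2.** On every stream, at most $n_j$ rounds of phase $j$ satisfy $|p_t-y_t|\ge1/8$.

*Proof.* Fix $i$ and consider the mean of $W$ on a subsample of rate $2^{-i}$. By Lemma 2.1, it starts at no more than $5d$, and round $\tau$ lowers it by at least $2^{-i}|q_{\tau,i}-y_\tau|$. After round $t$ it is at least $-5\cdot2^{-i}\,\mathrm{OPT}_t$. Hence
$$\sum_{\tau\le t}|q_{\tau,i}-y_\tau|\le5d\,2^i+5\,\mathrm{OPT}_t .$$
If round $t$ is in phase $j$, then $\mathrm{OPT}_{t-1}<d2^{j+1}$, and so $\mathrm{OPT}_t\le d2^{j+1}$. Apply the inequality with $i=j$ and with $i=j+1$. The values $|p_\tau-y_\tau|$ in phase $j$ then sum to at most $35d2^j=n_j/8$. ∎

**Lemma 4.3.** FadeEnsembles is $(\varepsilon,\delta)$-private.

*Proof.* Fix a deterministic adversary. The visible predictions so far determine two streams, one for each value of $b$, that differ only in the challenge round. The withheld prediction has no effect on the algorithm's state. Consider an ordinary round. Let $p^0,p^1$ be its votes in the two streams, and let $j$ be its phase in stream $0$.

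We first show that
$$|p^0-p^1|\le2^{2-j}\le1/L_j .$$
Changing one example changes $q_{t,i}$ by at most $2^{-i}$. It changes $k_t$ by at most $1$, and therefore changes $\log_2k_t$ by at most $3\cdot2^{-j}$. For fixed values $q_{t,i}$, the vote is a $1$-Lipschitz function of $\log_2k_t$. Adding the two effects gives the bound.

If $p^0\notin[\frac18,\frac78]$, then both streams produce the same deterministic prediction. Otherwise call the round *open*. An open round has $|p^0-y_t|\ge1/8$ whatever its label is. By Lemma 4.2, every history has at most $n_j$ open rounds in phase $j$. There are two kinds.

- Suppose that $p^0\le\frac14+\frac2{L_j}$. Then both votes are at most $\frac14+\frac3{L_j}\le\frac12$. In both streams, the prediction is $1$ with probability at most $e^{4-L_j/3}=\beta/(n_j2^j)$. The case $p^0\ge\frac34-\frac2{L_j}$ is symmetric.
- Otherwise, both votes lie in $[\frac14+\frac1{L_j},\frac34-\frac1{L_j}]$. On this interval the log-odds of $\phi$ have derivative at most $2L_j^2$. So the two laws of the prediction have likelihood ratio in $[e^{-\nu_j},e^{\nu_j}]$.

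Modify both processes so that they always output the likely label in open rounds of the first kind. This changes each of them by at most $\sum_{j\ge1}\beta2^{-j}=\beta$ in total variation. By the choice of $j_0$, Lemma 2.2 applies to the modified processes. The original processes therefore satisfy Definition 1.1 with additive term $(2+e^\varepsilon)\beta\le\delta$. ∎

*Proof of Theorem 4.1.* Privacy is Lemma 4.3. A mistake is possible only when $|p_t-y_t|>1/4$. By Lemma 4.2, the number of mistakes in $T$ rounds is at most
$$\sum_{j\le\log_2k_T}n_j\le560\,d\,k_T\le560\,(d\,2^{j_0}+\mathrm{OPT}).\qquad∎$$
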